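# Absence of continuous symmetry breaking for systems of stochastic reaction-diffusion equations on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider systems of reaction-diffusion equations on the real line, driven by nondegenerate multiplicative space-time white noise of arbitrary strength. We assume no gradient structure and no comparison principle, so the noiseless system may have Turing patterns, wave trains or stable oscillations. We prove that none of these can persist in law. Every limit point of the law of a solution is an invariant measure. Every invariant measure is preserved by spatial translations and by all continuous internal symmetries of the equation. Every ergodic invariant measure is mixing in time and in space. As an application, gradient systems with a possibly non-convex potential converge to their Gibbs measure, uniformly in the initial condition. The proof uses a feedback control that makes a solution follow a slowly deformed copy of itself at vanishing total energy.

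## 1 Introduction

This paper concerns the long-time behavior of the $r$-component system

$$\partial_t u=D\,\partial_x^2u+f(u)+g(u)\dot W,\qquad t>0,\ x\in\mathbb R. \tag{1.1}$$

Here $D$ is a positive diagonal matrix and $f:\mathbb R^r\to\mathbb R^r$ is locally Lipschitz and superlinearly dissipative. The matrix $g$ is bounded, Lipschitz and uniformly invertible, and $\dot W$ is an $\mathbb R^r$-valued space-time white noise.

The equation is unchanged by translations of space and time. In examples such as the complex Ginzburg–Landau equation it is also unchanged by a continuous group acting on the values of $u$. Without noise, these symmetries are broken by periodic patterns, fronts and oscillations. Our purpose is to decide whether they can be broken in law when the noise is present:

1. Can an invariant measure fail to be translation invariant?
2. Can the law of a solution oscillate periodically, or travel?
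3. Can an invariant measure break a continuous internal symmetry?

Negative answers are expected in one dimension; see [12] for the physical argument against oscillations. We know of no proof for (1.1) outside the cases where the invariant measure is known to be unique. We show that all three answers are negative (Theorems 4.1 and 4.2).

For Gibbs measures, the absence of continuous symmetry breaking in low dimensions is the Mermin–Wagner theorem [19, 6, 9]. Its proofs use the Hamiltonian, and (1.1) has none in general. The closest earlier results out of equilibrium are due to Mountford [21] and Ramírez and Varadhan [23]. They proved that limit points of one-dimensional finite-range particle systems are invariant, and Ramírez [22] treated lattice diffusions. Those theorems concern time translations of lattice models. Some locality is necessary, since periodic laws occur in mean-field models [26] and in long-range ones [17].

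For Ginzburg–Landau equations on unbounded domains, invariant measures were constructed in [7, 24]. Recent work such as [28] addresses their small-noise asymptotics. For gradient equations on the line, the reversible measures are Gibbs measures [16, 10], and uniqueness of the invariant measure can be reached by comparison for a single equation or by contraction for a convex potential. Theorem 4.4 gives uniqueness and convergence for non-convex systems. It is a continuum counterpart of the lattice results of Holley and Stroock [15] and Fritz [8].

The lattice method slowly changes the speed of time inside a backward light cone and bounds the relative entropy of this change. For (1.1) that entropy is infinite, because a time change alters the intensity of the white noise. A slow spatial translation meets a similar obstacle. It produces a drift proportional to $\partial_xu$, which is not a function.

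We remove these obstacles with an idea from the work of Salins and Spiliopoulos on exit problems [25, Theorem 5.7]. They could not join two given states by a controlled path, but they could steer one trajectory onto another. Their control uses $g^{-1}$ to cancel the difference of the reaction terms and adds a restoring force. We use a control of this form to make a solution follow a deformed solution. If the deformation proceeds at rate $\delta$, the control costs $O(\delta^2)$ per unit of space-time volume, although the deformation itself is singular. In one dimension, a deformation of total size one can then be spread over the light cone at vanishing total cost.

Our restoring force is linear, as in the asymptotic and generalized couplings of [13, 4, 14]. The logarithmic profile of the deformation is the usual one in Mermin–Wagner arguments.

Two assumptions deserve comment. Invertibility of $g$ is what makes the control admissible. Superlinear dissipation gives bounds independent of the initial condition, as in [25]. It also gives tails light enough that the light cone over a time $T$ has slope $o(\log T)$, which is the margin the argument needs.

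We do not prove uniqueness of the invariant measure for non-gradient systems, and we say nothing about discrete symmetries. The non-ergodic one-dimensional automaton of Gács [11] suggests that uniqueness cannot be expected in this generality.

Section 2 lists the assumptions, and Section 3 states the properties of solutions that we need. The main results are in Section 4. Section 5 constructs the control. Sections 6 and 7 prove Theorems 4.1 and 4.2, and Section 8 treats gradient systems. The results of Section 3 are proved in Appendix A.

## 2 Assumptions and notation

Write $\mathbb R^r=\mathbb R^{r_1}\times\dots\times\mathbb R^{r_k}$ and $z=(z^1,\dots,z^k)$. We suppose that $(Dz)^j=d_jz^j$ with $d_j>0$, and we set $|z|_*=\max_j|z^j|$.

**Assumption 2.1.** There are $p>1$ and $\kappa,C>0$ such that

(a) $|f(z)-f(z')|\le C(1+|z|+|z'|)^{p-1}|z-z'|$ for all $z,z'$;

(b) $f^j(z)\cdot z^j\le C-\kappa|z|_*^{p+1}$ whenever $|z^j|=|z|_*$.

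With one-dimensional blocks, this covers arbitrary diffusivities and $f_i(z)=-\lambda_iz_i^p+q_i(z)$, where $p\ge3$ is odd, $\lambda_i>0$ and the $q_i$ are polynomials of lower degree. This class contains systems with a Turing instability. With a single block $\mathbb R^2=\mathbb C$, it covers the Ginzburg–Landau nonlinearity $f(z)=(1+i\omega)z-(1+i\omega')|z|^2z$.

**Assumption 2.2.** The map $g:\mathbb R^r\to\mathbb R^{r\times r}$ is Lipschitz, and there are $0<\kappa_0\le\kappa_1$ with $\kappa_0|h|\le|g(z)h|\le\kappa_1|h|$ for all $z,h$.

Both assumptions are in force throughout. Put $a=gg^{\mathsf T}$. A matrix $B$ *generates a symmetry* if every $Q=e^{\theta B}$, $\theta\in\mathbb R$, satisfies

$$QD=DQ,\qquad f(Qz)=Qf(z),\qquad a(Qz)=Qa(z)Q^{\mathsf T}. \tag{2.1}$$

The choice $B=0$ is always allowed.

Let $S(t)=e^{tD\partial_x^2}$, with kernel $G_t$. We write $\|\cdot\|_m$ for the $L^m$ norm of a random variable and $\langle\cdot,\cdot\rangle$ for the spatial $L^2$ pairing. Set

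$$\gamma=\frac2{p+3},\qquad E_N=\{\varphi\in C(\mathbb R;\mathbb R^r):|\varphi(x)|_*\le N\log^\gamma(2+|x|)\ \text{for all }x\},\qquad E=\bigcup_NE_N .$$

These sets carry the topology of locally uniform convergence, and each $E_N$ is closed. The translations $\vartheta_b\varphi=\varphi(\cdot+b)$ preserve $E$. Let $\mathcal C$ be the class of functions $F(\varphi)=\phi(\varphi(x_1),\dots,\varphi(x_l))$ with $\phi$ bounded and Lipschitz. This class determines probability measures on $E$.

Let $W$ be a white noise on a filtered probability space, $U$ a space-time region and $\sigma$ a stopping time. A continuous adapted field $u$ *solves (1.1) in $U$ up to $\sigma$* if

$$\langle u(t),\phi(t)\rangle=\int_0^t\big(\langle u,\partial_s\phi+D\partial_x^2\phi\rangle+\langle f(u),\phi\rangle\big)ds+\int_0^t\!\!\int\phi\cdot g(u)\,W(dx,ds)$$

for all $t\le\sigma$ and all smooth $\phi$ compactly supported in the interior of $U$. A *solution* corresponds to $U=[0,\infty)\times\mathbb R$ and $\sigma=\infty$. When the terms have moments bounded uniformly in $x$, this formulation is equivalent to the mild one [27].

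## 3 The solution and its properties

The first result is local and requires no information about $u$ outside a box. Its barrier argument and its exponent follow Moinat and Weber [20].

**Theorem 3.1.** There are $c,C>0$ with the following property. If $s\ge1$ and $u$ solves (1.1) in $[s-1,s+1]\times[x-2,x+2]$ up to $\sigma$, then for every $M>0$

$$\mathbb P\Big(\sup_{s\le t\le(s+1)\wedge\sigma,\ |y-x|\le1}|u(t,y)|_*\ge M\Big)\le Ce^{-cM^{1/\gamma}}. \tag{3.1}$$

The bound also holds for $s=0$ if $u$ solves (1.1) in $[0,1]\times[x-2,x+2]$ up to $\sigma$, $u(0)$ is deterministic, and $M\ge C\sup_{|y-x|\le2}|u(0,y)|_*$.

The second result bounds the speed at which a disturbance travels.

**Theorem 3.2.** There are $C_0,C\ge1$ with the following property. Let $M,R\ge1$ and $0\le t_0<T$, and set

$$\beta=C_0M^{(p-1)/2},\qquad \rho(t)=R+\beta(T-t),\qquad U=\{t_0\le t\le T,\ |x|\le\rho(t)+1\}.$$

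Let $u_1,u_2$ solve (1.1) in $U$ up to $\sigma\ge t_0$, with the same noise. Suppose they agree on $U\cap\{t=t_0\}$ and that $|u_i|_*\le M$ on $U\cap\{t<\sigma\}$. Then, for $t_0\le t\le T$ and $|x|\le\rho(t)$,

$$\big\|(u_1-u_2)(t,x)\mathbf 1_{\{t<\sigma\}}\big\|_2\le CMe^{|x|-\rho(t)} .$$

For an integer $n\ge3$, let $\varphi^n$ be $\varphi$ multiplied by the piecewise linear cutoff that equals $1$ on $[-n+1,n-1]$ and vanishes at $\pm n$. Let $u^n_\varphi$ solve (1.1) on the circle $\mathbb R/2n\mathbb Z$, with initial condition $\varphi^n$ and with the restriction of $W$ to $[-n,n]$ as noise.

**Theorem 3.3.** For each $\varphi\in E$, equation (1.1) has a pathwise unique solution $u_\varphi$ with $u_\varphi(0)=\varphi$. It is a measurable function of $(\varphi,W)$ and defines a Markov semigroup $P_t$ on $E$. Moreover:

(a) For every $m\ge2$, uniformly in $\varphi$, $x$ and $y$,
$$\|u_\varphi(t,x)\|_m\le C_m\quad(t\ge1),\qquad \|u_\varphi(t,x)-u_\varphi(t,y)\|_m\le C_m|x-y|^{1/2}\quad(t\ge2).$$
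Also $\mathbb P(u_\varphi(t)\notin E_N)\to0$ as $N\to\infty$, uniformly in $\varphi$ and $t\ge1$.

(b) As $n\to\infty$, $u^n_\varphi(t,x)-u_\varphi(t,x)\to0$ in probability, uniformly over $\varphi\in E_N$, $t\le T$ and $|x|\le n/2$, for any fixed $N$ and $T$.

(c) For $F\in\mathcal C$, the function $P_tF$ is continuous on each $E_N$.

## 4 Invariant measures and symmetries

Our main estimate says that every solution forgets its position along every continuous symmetry.

**Theorem 4.1.** Let $\tau\ge0$ and $b\in\mathbb R$, let $B$ generate a symmetry, and let $F\in\mathcal C$. There is $C$ such that for all $T\ge2$, $\varphi\in E$ and $x\in\mathbb R$,

$$\Big|\mathbb EF\big(\vartheta_xu_\varphi(T)\big)-\mathbb EF\big(e^B\vartheta_{x+b}u_\varphi(T+\tau)\big)\Big|\le\frac C{(\log T)^{\gamma}} .$$

The proof is in Section 6. Let $\mathcal I$ be the set of probability measures on $E$ that are invariant under $P_t$.

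**Theorem 4.2.**

(a) Let $\nu_n$ be any probability measures on $E$ and let $t_n\to\infty$. The sequence $\nu_nP_{t_n}$ is tight, and all its limit points belong to $\mathcal I$.

(b) Every $\nu\in\mathcal I$ is preserved by all translations $\vartheta_b$, and by $e^B$ whenever $B$ generates a symmetry.

(c) If $\nu\in\mathcal I$ is ergodic for $P_t$, then for $F,H\in\mathcal C$,
$$\lim_{t\to\infty}\|P_tF-\nu(F)\|_{L^2(\nu)}=0,\qquad \lim_{|b|\to\infty}\nu\big(F\cdot H\circ\vartheta_b\big)=\nu(F)\nu(H).$$

The proof is in Section 7. Part (c) excludes hidden order as well. For example, an ergodic invariant measure cannot be a periodic pattern with a random phase.

**Corollary 4.3.** If $\nu P_{t_*}$ is a spatial translate of $\nu$ for some $t_*>0$, then $\nu\in\mathcal I$. Thus there are no nontrivial time-periodic or travelling laws.

*Proof.* The semigroup commutes with translations. Hence $\nu=\nu_nP_{nt_*}$ for suitable translates $\nu_n$ of $\nu$, and Theorem 4.2(a) applies. ∎

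For gradient systems we can identify $\mathcal I$. Let $D=I$, with a single block, and let $f=-\nabla V$ and $g=\sqrt2\,I$. Assumption 2.1 gives $V(z)\ge c|z|^{p+1}-C$. Hence $\mathsf H=-\frac12\Delta+V$ on $L^2(\mathbb R^r)$ has a spectral gap above a simple lowest eigenvalue, with a positive normalized eigenfunction $\psi$. The *Gibbs measure* $\mu$ is the law of the stationary diffusion, indexed by $x\in\mathbb R$, with generator $\frac12\Delta+\nabla\log\psi\cdot\nabla$.

**Theorem 4.4.** In this setting, suppose that $V$ is the sum of a convex function and a bounded function. Then $\mathcal I=\{\mu\}$, and for every $F\in\mathcal C$,

$$\lim_{t\to\infty}\sup_{\varphi\in E}|P_tF(\varphi)-\mu(F)|=0 .$$

This includes $V(z)=\lambda(|z|^2-1)^2$ for every $\lambda>0$ and every $r$. The proof is in Section 8.

## 5 Controllability along a slow deformation

Fix $\tau,b,B$ as in Theorem 4.1. Let $\varphi\in E$, $u=u_\varphi$ and $T\ge4$. Constants in this section and the next do not depend on $\varphi$ or $T$.

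### 5.1 The deformed solution

Put $T_*=T+\sqrt T$ and $\Lambda=\log\big((T_*-2)/\sqrt T\big)$, so that $\Lambda\ge\frac12\log T$. Define

$$\delta(t)=\frac{\mathbf 1_{[2,T]}(t)}{\Lambda(T_*-t)},\qquad \theta(t)=\int_0^t\delta(s)\,ds .$$

The function $\delta$ is increasing on $[2,T]$, and

$$\theta(T)=1,\qquad \delta(T)\le CT^{-1/2},\qquad \int_2^T\delta(t)^2(T_*-t)\,dt=\frac1\Lambda . \tag{5.1}$$

For $0\le t\le T$, let

$$\tilde u(t,x)=e^{\theta(t)B}\,u\big(t+\tau\theta(t),\,x+b\theta(t)\big),\qquad \tilde{\mathcal F}_t=\mathcal F_{t+\tau\theta(t)} .$$

Then $\tilde u=u$ on $[0,2]$ and $\tilde u(T)=e^B\vartheta_bu(T+\tau)$. On $[2,T]$ the field $\tilde u$ inherits the moment bounds of Theorem 3.3(a).

**Lemma 5.1.** There is an $(\tilde{\mathcal F}_t)$-white noise $\tilde W$, equal to $W$ on $[0,2]$, such that in the weak sense

$$\partial_t\tilde u=(1+\tau\delta)\big(D\partial_x^2\tilde u+f(\tilde u)\big)+\delta\,(b\,\partial_x\tilde u+B\tilde u)+\sqrt{1+\tau\delta}\;g(\tilde u)\dot{\tilde W}. \tag{5.2}$$

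*Proof.* Write $s=t+\tau\theta(t)$ and $Q=e^{\theta(t)B}$. For a test function $\phi$ we have $\langle\tilde u(t),\phi(t)\rangle=\langle u(s),\hat\phi(s)\rangle$, where $\hat\phi(s,y)=Q^{\mathsf T}\phi(t,y-b\theta(t))$. Apply the weak form of (1.1) to $\hat\phi$. The chain rule and (2.1) give the drift in (5.2).

The remaining term is the integral of $\phi$ against an orthogonal martingale measure $\mathcal M$. By (2.1), its covariance is $(1+\tau\delta)\,a(\tilde u)\,dx\,dt$. By Lévy's characterization, $\tilde W=(1+\tau\delta)^{-1/2}g(\tilde u)^{-1}\mathcal M$ is a white noise. ∎

### 5.2 The control

Equation (5.2) differs from (1.1) by singular terms. The next theorem shows that an ordinary function of size $\delta$ compensates for them, up to an error of size $\delta$.

**Theorem 5.2.** There are adapted fields $v$ and $k$ on $[0,T]\times\mathbb R$, with $v$ continuous, such that $v=u$ and $k=0$ for $t\le2$,

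$$\partial_tv=D\partial_x^2v+f(v)+k+g(v)\dot{\tilde W}, \tag{5.3}$$

and, for $2\le t\le T$ and all $x$,

$$\|v(t,x)-\tilde u(t,x)\|_2+\|k(t,x)\|_2\le C\delta(t). \tag{5.4}$$

*Proof.* Let $\lambda\ge1$, to be chosen below. On $[2,T]$, let $v$ solve

$$\partial_tv=D\partial_x^2v+f(\tilde u)-\lambda(v-\tilde u)+g(v)\dot{\tilde W},\qquad v(2)=u(2).$$

This equation is globally Lipschitz in $v$, and its data have bounded moments. Picard iteration gives a continuous solution whose moments are bounded on $[2,T]\times\mathbb R$. Equation (5.3) holds with

$$k=f(\tilde u)-f(v)-\lambda w,\qquad w=v-\tilde u .$$

By Lemma 5.1,

$$\begin{aligned}w(t)={}&\int_2^te^{-\lambda(t-s)}S(t-s)\big[g(v)-\sqrt{1+\tau\delta(s)}\,g(\tilde u)\big]\,d\tilde W(s)\\&-\int_2^te^{-\lambda(t-s)}\delta(s)\,S(t-s)\big[\tau D\partial_x^2\tilde u+\tau f(\tilde u)+b\,\partial_x\tilde u+B\tilde u\big]\,ds .\end{aligned} \tag{5.5}$$

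Here the derivatives act on the heat kernel. Take $m=4p$. Since $\partial_y^2G_h$ has integral zero, Theorem 3.3(a) gives

$$\|\partial_x^2S(h)\tilde u(s)(x)\|_m\le\int|\partial_y^2G_h(y)|\,\|\tilde u(s,x-y)-\tilde u(s,x)\|_m\,dy\le Ch^{-3/4}.$$

Likewise $\|\partial_xS(h)\tilde u(s)(x)\|_m\le Ch^{-1/4}$. These singularities are integrable. Thus (5.5) is justified by testing the weak equation with $e^{-\lambda(t-s)}G_{t+\varepsilon-s}(x-\cdot)$ and letting $\varepsilon\to0$. Because $\delta$ is increasing, the second line of (5.5) has $L^m$ norm at most $C\delta(t)$.

Let $K=\sup_{2\le t\le T,\,x}\|w(t,x)\|_m/\delta(t)$, which is finite. The bracket in the first line of (5.5) has $L^m$ norm at most $C(K+1)\delta(s)$. By the Burkholder and Minkowski inequalities, the $L^m$ norm of that line is at most

$$C(K+1)\delta(t)\Big(\int_0^\infty e^{-2\lambda h}h^{-1/2}dh\Big)^{1/2}\le C\lambda^{-1/4}(K+1)\delta(t).$$

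Hence $K\le C\lambda^{-1/4}K+C$, with $C$ independent of $\lambda$. Fixing $\lambda$ large gives $K\le C$. In particular, $\|v(t,x)\|_m\le C$. Finally, Assumption 2.1(a) yields

$$\|k\|_2\le\lambda\|w\|_2+C\big\|(1+|\tilde u|+|v|)^{p-1}\big\|_4\|w\|_4\le C\delta(t).\qquad∎$$

## 6 Proof of Theorem 4.1: Asymptotic invariance

Since $\vartheta_xu_\varphi$ has the law of $u_{\vartheta_x\varphi}$, we may take $x=0$. We may also assume that $T$ is large. On the whole line the control $k$ has infinite energy, so we change the noise only inside a cone.

### 6.1 The change of measure

Let $M=C_1(\log T)^\gamma$, with $C_1$ so large that the right side of (3.1) is at most $CT^{-4}$. The speed in Theorem 3.2 is then

$$\beta=C_0M^{(p-1)/2}=C(\log T)^{1-2\gamma}.$$

Put $\rho(t)=\beta(T_*-t)$, which corresponds to $R=\beta\sqrt T$. Define

$$U=\{2\le t\le T,\ |x|\le\rho(t)+1\},\qquad U'=\{0\le t\le T,\ |x|\le2\rho(t)\},$$

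$$J(t)=\int_0^t\!\!\int_{|x|\le2\rho(s)}|g(v)^{-1}k|^2\,dx\,ds .$$

By Assumption 2.2, (5.4) and (5.1),

$$\mathbb EJ(T)\le C\beta\int_2^T\delta(t)^2(T_*-t)\,dt=\frac{C\beta}\Lambda\le C(\log T)^{-2\gamma}. \tag{6.1}$$

Let $\sigma_0=\inf\{t\le T:J(t)\ge1\}$, with $\inf\emptyset=\infty$, and put

$$h=g(v)^{-1}k\,\mathbf 1_{U'}\mathbf 1_{\{t\le\sigma_0\}},\qquad \frac{d\mathbb Q}{d\mathbb P}=\exp\Big(-\iint h\cdot d\tilde W-\frac12\iint|h|^2\Big).$$

Since $\iint|h|^2\le1$, Girsanov's theorem applies. Under $\mathbb Q$, the noise $\dot W'=\dot{\tilde W}+h$ is white on $[0,T]$. The relative entropy of $\mathbb P$ with respect to $\mathbb Q$ is $\frac12\mathbb E\iint|h|^2$. Pinsker's inequality, Markov's inequality and (6.1) therefore give

$$\|\mathbb P-\mathbb Q\|_{TV}+\mathbb Q(\sigma_0\le T)\le C(\log T)^{-\gamma}. \tag{6.2}$$

### 6.2 Comparison with an uncontrolled solution

In this subsection we work under $\mathbb Q$. Let $u'$ be the solution of (1.1) started from $\varphi$ and driven by $W'$. By Theorem 3.3,

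$$\mathbb E^{\mathbb Q}F(u'(T))=\mathbb EF(u(T)), \tag{6.3}$$

and $u'=u=v$ on $[0,2]$. By (5.3), the field $v$ solves (1.1) with the same noise $W'$, in $U'$ and up to $\sigma_0\wedge T$.

The cone $U$ is covered by at most $T^3$ boxes $[s,s+1]\times[y-1,y+1]$ with $s\ge2$, each of which meets $U$. Their enlargements $[s-1,s+1]\times[y-2,y+2]$, cut off at time $T$, lie in $U'$. This holds because $\rho\ge\beta\sqrt T\ge2\beta+4$ on $[0,T]$.

Let $\sigma$ be the minimum of $\sigma_0$ and the first time at which $\max(|v|_*,|u'|_*)\ge M$ somewhere in $U$. Apply Theorem 3.1 to $v$ and to $u'$ in each box. With (6.2), this gives

$$\mathbb Q(\sigma\le T)\le\mathbb Q(\sigma_0\le T)+CT^{-1}\le C(\log T)^{-\gamma}.$$

Now apply Theorem 3.2 with $t_0=2$ at the finitely many points on which $F$ depends. Since $\rho(T)\ge\sqrt T$,

$$\mathbb E^{\mathbb Q}|F(u'(T))-F(v(T))|\le C\,\mathbb Q(\sigma\le T)+CMe^{-\sqrt T}\le C(\log T)^{-\gamma}. \tag{6.4}$$

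### 6.3 Conclusion

By (6.2), the expectations of $F(v(T))$ under $\mathbb Q$ and $\mathbb P$ differ by at most $C(\log T)^{-\gamma}$. By (5.4) and (5.1),

$$\mathbb E|F(v(T))-F(\tilde u(T))|\le CT^{-1/2}.$$

Since $\tilde u(T)=e^B\vartheta_bu(T+\tau)$, these two facts together with (6.3) and (6.4) prove the theorem. ∎

## 7 Proof of Theorem 4.2: Structure of the invariant measures

**(a)** Tightness in $C(\mathbb R;\mathbb R^r)$ follows from Theorem 3.3(a) and Kolmogorov's criterion. Suppose that $\pi_n=\nu_nP_{t_n}$ converges to $\nu$ along a subsequence. The sets $E_N$ are closed, and $\pi_n(E_N)\to1$ as $N\to\infty$ uniformly in large $n$. Hence $\nu(E)=1$.

Let $F\in\mathcal C$ and $\tau\ge0$. By Theorem 3.3(c), the restriction of $P_\tau F$ to $E_N$ has a continuous extension to $C(\mathbb R;\mathbb R^r)$ with the same bound. Letting first $n$ and then $N$ tend to infinity shows that $\pi_n(P_\tau F)\to\nu(P_\tau F)$. Theorem 4.1, with $b=0$ and $B=0$, gives $\pi_n(P_\tau F-F)\to0$. Thus $\nu P_\tau=\nu$.

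**(b)** Take $\tau=0$ in Theorem 4.1 and integrate in $\varphi$ against $\nu$. By invariance,

$$|\nu(F)-\nu(F\circ e^B\vartheta_b)|\le C(\log T)^{-\gamma}$$

for every $T$. Let $T\to\infty$.

**(c)** Let $A_sF=s^{-1}\int_0^sP_\tau F\,d\tau$. Since $P_t$ is a contraction on $L^2(\nu)$,

$$\|P_tF-\nu(F)\|_{L^2(\nu)}\le\frac1s\int_0^s\|P_tF-P_{t+\tau}F\|_{L^2(\nu)}\,d\tau+\|A_sF-\nu(F)\|_{L^2(\nu)} .$$

As $t\to\infty$, the first term vanishes by Theorem 4.1 and bounded convergence. As $s\to\infty$, the second vanishes by the mean ergodic theorem. This proves the first limit.

For the second, fix $t$ and let $\varphi$ have law $\nu$. By Theorem 3.3(b), $F(u^n_\varphi(t))$ approximates $F(u_\varphi(t))$ in $L^1$ as $n\to\infty$. It depends only on $\varphi$ and $W$ over $[-n,n]$. By part (b), $H(\vartheta_bu_\varphi(t))$ has a corresponding approximation over $[b-n,b+n]$, with an error independent of $b$.

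When $|b|>2n$, the two approximations are conditionally independent given $\varphi$. Therefore

$$\lim_{|b|\to\infty}\Big|\nu(F\cdot H\circ\vartheta_b)-\nu\big(P_tF\cdot(P_tH)\circ\vartheta_b\big)\Big|=0 .$$

The last integral differs from $\nu(F)\nu(H)$ by at most

$$\|H\|_\infty\|P_tF-\nu(F)\|_{L^2(\nu)}+\|F\|_\infty\|P_tH-\nu(H)\|_{L^2(\nu)} .$$

Let $t\to\infty$. ∎

## 8 Uniqueness under a gradient assumption

We prove Theorem 4.4. By Theorem 4.2(a), the set $\mathcal I$ is nonempty, and it suffices to show that every $\nu\in\mathcal I$ equals $\mu$. Indeed, the uniform convergence then follows by applying Theorem 4.2(a) to arbitrary sequences of Dirac masses.

By Theorem 4.2(b), $\nu$ is translation invariant. This allows us to use the entropy method of [15, 8].

Let $\mu_n$ be the probability measure on the circle $\mathbb R/2n\mathbb Z$ obtained by weighting Brownian loop measure with $\exp(-\int V)$. The dynamics on the circle is symmetric with respect to $\mu_n$. Its Dirichlet form $\mathcal D_n$ is the closure of $\int|\nabla\Phi|_{L^2}^2\,d\mu_n$, defined on smooth cylinder functions $\Phi$. Indeed, the diffusion associated with this form solves the equation [1], and solutions are unique.

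For an interval $I$, let $\Gamma_I$ be the kernel that resamples a path inside $I$. The new piece is a Brownian bridge with the given endpoint values, weighted by $\exp(-\int_IV)$. Under $\mu_n$, the operator $\Gamma_I$ is conditional expectation given the path outside $I$.

**Lemma 8.1.** Let $\varphi$ have law $\nu$ and let $u^n=u^n_\varphi$. The law of $u^n(1)$ has relative entropy at most $Cn$ with respect to $\mu_n$.

*Proof.* With additive noise, two trajectories can be merged exactly, as in [25] and in the couplings by change of measure of [2]. Let $\zeta$ have law $\mu_n$, independently of $(\varphi,W)$, and set

$$y(t)=u^n(t)+(1-t)S(t)(\zeta-\varphi^n),\qquad 0\le t\le1 .$$

Then $y(0)=\zeta$ and $y(1)=u^n(1)$. Moreover, $y$ solves the equation with noise $\dot W+k/\sqrt2$, where

$$k=f(u^n)-f(y)-S(t)(\zeta-\varphi^n).$$

Since $\nu$ and $\mu_n$ are invariant, Theorem 3.1 bounds all moments of the suprema of $\varphi$ and $\zeta$ over unit intervals, uniformly in $n$ and in the interval. The case $s=0$ of that theorem, applied conditionally on $\varphi$, then bounds the moments of $u^n(t,x)$ for $t\le1$. Hence $\mathbb E\int_0^1\!\int|k|^2\le Cn$.

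An adapted shift $h$ of a white noise produces a law whose relative entropy is at most $\frac12\mathbb E\iint|h|^2$ [18]. Apply this conditionally on $\zeta$, and push forward by the solution map at time $1$. The unshifted noise gives the law $\mu_n$, so the lemma follows. ∎

**Lemma 8.2.** If $F\in\mathcal C$ depends only on points of a bounded interval $I$, then $\nu(F)=\nu(\Gamma_IF)$.

*Proof.* Let $\varrho_t$ be the density of $u^n(t)$ with respect to $\mu_n$. The entropy dissipation inequality for symmetric Markov semigroups [3] and Lemma 8.1 give

$$4\int_1^\infty\mathcal D_n(\sqrt{\varrho_t})\,dt\le Cn . \tag{8.1}$$

The Brownian bridge on $I$ satisfies a Poincaré inequality for the $L^2(I)$ gradient, with a constant independent of its endpoint values. A log-concave weight does not increase this constant, and a weight with bounded logarithm changes it by a bounded factor [3]. Thus $\Gamma_I$ satisfies a Poincaré inequality uniformly in the endpoint values. Integrating over the translates of $I$ and passing to the closure, we obtain

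$$\int_{-n}^n\|\Phi-\Gamma_{x+I}\Phi\|_{L^2(\mu_n)}^2\,dx\le C_I\,\mathcal D_n(\Phi) \tag{8.2}$$

for every $\Phi$ in the domain of $\mathcal D_n$.

For a probability density $\varrho$ and a conditional expectation $\Gamma$, we have

$$\|\varrho-\Gamma\varrho\|_{L^1}\le2\|\varrho-(\Gamma\sqrt\varrho)^2\|_{L^1}\le4\|\sqrt\varrho-\Gamma\sqrt\varrho\|_{L^2}.$$

Put $H=F-\Gamma_IF$. Since $\Gamma_{x+I}$ is self-adjoint, this inequality, (8.1) and (8.2) imply

$$\int_1^\infty\!\!\int_{-n}^n\big|\mathbb EH(\vartheta_xu^n(t))\big|^2\,dx\,dt\le Cn .$$

The function $H$ is bounded, continuous and depends on finitely many point values. By Theorem 3.3(b) and the invariance of $\nu$ in both time and space, $\mathbb EH(\vartheta_xu^n(t))\to\nu(H)$ uniformly for $1\le t\le1+s$ and $|x|\le n/4$. Restrict the integral to this set, divide by $n$, and let $n\to\infty$. This gives $s\,\nu(H)^2\le C$ for every $s$, so $\nu(H)=0$. ∎

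*Proof of Theorem 4.4.* Let $F\in\mathcal C$ depend on points of $[-\ell_0,\ell_0]$, and let $q_s$ be the kernel of $e^{-s\mathsf H}$. Let $K_F$ be the bounded operator on $L^2(\mathbb R^r)$ given by the Feynman–Kac integral over $[-\ell_0,\ell_0]$ with the factor $F$ inserted. For $\ell>\ell_0$, write $z=\varphi(-\ell)$, $z'=\varphi(\ell)$ and $s=\ell-\ell_0$. Then

$$\Gamma_{[-\ell,\ell]}F(\varphi)=\frac{\langle q_s(z,\cdot),K_Fq_s(z',\cdot)\rangle}{\langle q_s(z,\cdot),K_1q_s(z',\cdot)\rangle}.$$

Let $e_0$ be the lowest eigenvalue of $\mathsf H$. By the spectral gap, $e^{se_0}q_s(z,\cdot)\to\psi(z)\psi$ in $L^2$, locally uniformly in $z$. The ratio therefore converges to $\langle\psi,K_F\psi\rangle/\langle\psi,K_1\psi\rangle=\mu(F)$, locally uniformly in $(z,z')$.

The laws of $\varphi(\pm\ell)$ under $\nu$ do not depend on $\ell$. Letting $\ell\to\infty$ in Lemma 8.2 gives $\nu(F)=\mu(F)$. ∎

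## Appendix A. Proof of Theorems 3.1, 3.2 and 3.3

*Proof of Theorem 3.1.* Let $\alpha=2/(p-1)$ and $\ell\le1$. Consider a cylinder $\mathcal Q=(t_1,t_1+\ell^2]\times(x_1-\ell,x_1+\ell)$ inside the given box. Let $Z$ be the stochastic convolution of $g(u)\mathbf 1_{\mathcal Q}\mathbf 1_{\{t\le\sigma\}}$, and put $Z^*=\sup_{\mathcal Q}|Z|_*$. Because $g$ is bounded, parabolic scaling and the standard Gaussian tail bound for stochastic convolutions (see, for example, [5]) give

$$\mathbb P(Z^*\ge K)\le Ce^{-cK^2/\ell}. \tag{A.1}$$

On $\mathcal Q\cap\{t<\sigma\}$, the field $y=u-Z$ solves $\partial_ty=D\partial_x^2y+f(y+Z)$. Since $Z$ is Hölder continuous, interior parabolic regularity shows that $y$ is a classical solution. With $\xi=x-x_1$, define

$$\Phi=A\big[1+Z^*+(t-t_1)^{-\alpha/2}+(\ell-\xi)^{-\alpha}+(\ell+\xi)^{-\alpha}\big].$$

As $\alpha+2=\alpha p$, we have $|\partial_t\Phi|+|\partial_x^2\Phi|\le CA^{1-p}\Phi^p$.

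We claim that $|y|_*<\Phi$ if $A$ is a sufficiently large constant. Otherwise, since $\Phi$ blows up at the parabolic boundary, there is a first point at which $|y^j|=|y|_*=\Phi$ for some $j$. Let $e=y^j/|y^j|$ at that point. There $|Z|_*\le\Phi/A$ and $\Phi\ge A$, so Assumption 2.1 gives

$$e\cdot f^j(y+Z)\le C\Phi^{-1}-\kappa\Phi^p+CA^{-1}\Phi^p\le-\tfrac\kappa2\Phi^p .$$

The function $e\cdot y^j-\Phi$ is nonpositive up to that time and vanishes at that point. Hence $\partial_t\Phi\le d_j\partial_x^2\Phi-\frac\kappa2\Phi^p$ there, which is impossible for large $A$.

On the inner part $\{t\ge t_1+\ell^2/2,\ |\xi|\le\ell/2\}$ of the cylinder, it follows that $|u|_*\le C(\ell^{-\alpha}+Z^*)$ for $t\le\sigma$. For large $M$, choose $\ell$ so that $C\ell^{-\alpha}=M/2$. By (A.1), the probability that $|u|_*$ reaches $M$ on the inner part is at most

$$C\exp\big(-cM^{2+(p-1)/2}\big)=C\exp(-cM^{1/\gamma}).$$

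The unit box is covered by $C\ell^{-3}$ inner parts, and this polynomial factor is absorbed by decreasing $c$. Bounded $M$ are handled by increasing $C$.

When $s=0$, treat times $t\le\ell^2$ with $t_1=0$, replacing $(t-t_1)^{-\alpha/2}$ in $\Phi$ by $\sup_{|\xi|\le\ell}|u(0,x_1+\xi)|_*$. ∎

*Proof of Theorem 3.2.* Let $\chi_0$ be smooth and $[0,1]$-valued, equal to $1$ on $(-\infty,0]$ and to $0$ on $[\frac12,\infty)$. Put $\chi(t,x)=\chi_0(|x|-\rho(t))$, $\bar u=u_1-u_2$ and $w=\chi\bar u$. For $t<\sigma$,

$$\begin{aligned}w(t)={}&\int_{t_0}^tS(t-s)\chi\big(f(u_1)-f(u_2)\big)ds+\int_{t_0}^tS(t-s)\chi\big(g(u_1)-g(u_2)\big)dW(s)\\&+\int_{t_0}^tS(t-s)\big[(\partial_s\chi+D\partial_x^2\chi)\bar u-2D\partial_x(\bar u\,\partial_x\chi)\big]ds .\end{aligned}$$

We may insert $\mathbf 1_{\{s<\sigma\}}$ in every integrand. For $\eta\ge1$, let

$$\omega(t,x)=e^{\eta(|x|-\rho(t))},\qquad K=\sup_{t,x}\frac{\|w(t,x)\mathbf 1_{\{t<\sigma\}}\|_2}{\omega(t,x)}<\infty .$$

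We have $\omega(t-h,y)\le\omega(t,x)e^{\eta|x-y|-\eta\beta h}$, and $\omega\ge1$ wherever a derivative of $\chi$ is nonzero. Gaussian integration gives a constant $C_2$ such that

$$\int\big(|G_h|+h^{1/2}|\partial_yG_h|\big)e^{\eta|y|}dy\le Ce^{C_2\eta^2h},\qquad \int|G_h|^2e^{2\eta|y|}dy\le Ch^{-1/2}e^{2C_2\eta^2h}.$$

Take $\beta=(C_2+1)\eta$, so that $e^{C_2\eta^2h-\eta\beta h}=e^{-\eta^2h}$. The first two integrands, before $S(t-s)$ is applied, are bounded by $CM^{p-1}|w|$ and $C|w|$ respectively. Also $|\partial_s\chi|\le C\beta$ and $|\bar u|\le CM$. Minkowski's inequality and the Itô isometry now give

$$K\le C\big(M^{p-1}\eta^{-2}+\eta^{-1/2}\big)K+CM\big(\beta\eta^{-2}+\eta^{-1}\big).$$

Choose $\eta$ to be a large constant multiple of $M^{(p-1)/2}$, which determines $C_0$. Then $K\le CM$. For $|x|\le\rho(t)$ we have $w=\bar u$ and $\omega\le e^{|x|-\rho(t)}$, which proves the theorem. ∎

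*Proof of Theorem 3.3.* On the circle, truncating $f$ gives a unique solution up to an explosion time. Theorem 3.1 is uniform in the stopping time, so there is no explosion. The solution $u^n_\varphi$ depends continuously, in probability, on the restriction of $\varphi$ to $[-n,n]$.

Fix $N,T$ and $\varphi\in E_N$. Let $\hat u$ be either $u^{n'}_\varphi$ with $n'>n$, or any solution on the line started from $\varphi$ with the same noise. By Theorem 3.1 there is a constant $C_N$ such that, outside an event of probability $O(n^{-2})$, both $u^n_\varphi$ and $\hat u$ are smaller than $M_n=C_N\log^\gamma n$ on $[0,T]\times[-n,n]$.

Apply Theorem 3.2 with $t_0=0$, $M=M_n$ and $R=3n/4$, stopping when this bound first fails. The cone lies inside $\{|x|\le n-1\}$ for large $n$, because $\beta=O(\log n)$. Hence, for every $\varepsilon>0$,

$$\sup_{t\le T,\ |x|\le n/2}\mathbb P\big(|u^n_\varphi(t,x)-\hat u(t,x)|>\varepsilon\big)\le Cn^{-2}+C\varepsilon^{-1}M_ne^{-n/4}. \tag{A.2}$$

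Thus $u^n_\varphi(t,x)$ is Cauchy in probability.

Next, multiply $u^n_\varphi$ by a fixed spatial cutoff and write the mild equation as in the previous proof. Theorem 3.1 bounds all moments of the integrands uniformly in $n$, so Kolmogorov's criterion gives tightness on compact space-time sets. The sequence therefore converges locally uniformly in probability. Its limit $u_\varphi$ is a solution and a measurable function of $(\varphi,W)$.

Estimate (A.2) gives pathwise uniqueness and part (b). Part (c) follows because $P_tF$ is, on each $E_N$, a uniform limit of the continuous functions $\mathbb EF(u^n_\varphi(t))$.

Summing (3.1) over unit boxes, with $M$ a large multiple of $\log^\gamma(2+|x|)$, shows that $u_\varphi(t)\in E$. It also gives the last assertion of (a). The Markov property then follows from uniqueness.

The first bound in (a) is immediate from (3.1). For the second, use the mild equation on $[t-1,t]$. The initial term and the drift term are Lipschitz in $x$ in every $L^m$. The stochastic term is handled by Burkholder's inequality and the bound

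$$\int_0^1\!\!\int|G_h(x-\xi)-G_h(y-\xi)|^2\,d\xi\,dh\le C|x-y|.\qquad∎$$
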